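# Complete localization for finitely many interacting particles in one dimension, at every disorder and every interaction strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove dynamical localization at all energies for any fixed number of interacting particles on ℤ, or on a strip, in an independent random potential with bounded densities. The disorder may be arbitrarily weak and the interaction arbitrarily strong. The interaction need only decay like some power of the distance, so Coulomb interactions are included. Eigenfunction correlators decay in the symmetrized distance between configurations. The decay is exponential for exponentially decaying interactions and stretched exponential in general.

## 1. Introduction

### 1.1 Model and result

Let $\Gamma=\mathbb Z\times\{1,\dots,W\}$ with nearest-neighbour edges; $W=1$ is the line. The first coordinate $\bar p$ of a site $p$ is its *column*. For configurations $x=(x_j)$ and $y=(y_j)$ of sites, put
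$$|x-y|=\max_j|\bar x_j-\bar y_j|,\qquad |x|=\max_j|\bar x_j|,\qquad d_S(x,y)=\min_{\pi}\max_j|\bar x_j-\bar y_{\pi(j)}|,$$
where $\pi$ runs over permutations. Let $\min x$ and $\max x$ be the extreme occupied columns, and let $\operatorname{diam}x=\max x-\min x$.

On $\ell^2(\Gamma^N)$ consider
$$H=\sum_{j=1}^N\big(T_j+V_{x_j}\big)+\sum_{\emptyset\ne I\subset\{1,\dots,N\}}U_I(x_I),$$
where $T_j$ is the adjacency operator of $\Gamma$ in the $j$-th variable. We assume the following.

**(V)** The real random variables $V_p$, $p\in\Gamma$, are independent. For some $K<\infty$ and $\eta\in(0,1]$, each has a density bounded by $K$ and satisfies $\mathbb E|V_p|^\eta\le K$.

**(U)** The $U_I$ are real and deterministic, and $|U_I(x_I)|\le A(1+\operatorname{diam}x_I)^{-\alpha}$ for some $A<\infty$ and $\alpha>0$.

We speak of the *exponential case* if $|U_I(x_I)|\le Ae^{-\alpha\operatorname{diam}x_I}$. This case includes bounded finite-range interactions.

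No smallness, sign or translation invariance is assumed. For example, $V_p$ may be uniform on $[-\lambda,\lambda]$ for any $\lambda>0$. The pair interaction may be $g\,\delta_{x_i,x_j}$ with any real $g$, or $q_iq_j/(1+|\bar x_i-\bar x_j|)$ with any real charges.

**Theorem 1.** *Assume (V) and (U). There are $C,c>0$ and $\beta\in(0,1]$, depending only on $N,W,K,\eta,A,\alpha$, such that for all $x,y\in\Gamma^N$*
$$\mathbb E\sup_{\|f\|_\infty\le1}|\langle\delta_x,f(H)\delta_y\rangle|\le Ce^{-c\,d_S(x,y)^\beta},\tag{1}$$
*where $f$ ranges over Borel functions on $\mathbb R$. In the exponential case $\beta=1$.*

*Almost surely $H$ has pure point spectrum and an orthonormal basis of eigenfunctions with $|\psi(x)|\le C_\psi e^{-c|x|^\beta}$.*

Taking $f(E)=e^{-itE}$ gives dynamical localization. If $H$ is permutation invariant, bosons and fermions are covered by restriction.

### 1.2 Previous results and what is new

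Shepelyansky [Sh] argued that two interacting particles can travel together much farther than the one-particle localization length. The question is whether such a cluster can escape to infinity. The rigorous results excluding this have been perturbative.

- **Strong disorder or weak interaction.** Chulaevsky and Suhov [CS1] proved localization at strong disorder; see also Klein and Nguyen [KN]. Aizenman and Warzel [AW1] proved complete dynamical localization for finite-range interactions in two regimes: strong disorder, and sufficiently weak interaction given one-particle localization. Ekanga's one-dimensional results [E] also require weak interaction.
- **Slowly decaying interactions.** Fauser and Warzel [FW] treated power-law interactions in the continuum, near the bottom of the spectrum. In one dimension they require $\alpha>48N-8$. Coulomb interactions are listed as a remaining challenge in [AW2].
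- **The distance.** The bounds of [AW1] use the Hausdorff distance, which does not detect the transfer of a particle between two occupied regions. Decay in $d_S$ is stated there as expected. At strong disorder it was addressed by Chulaevsky and Suhov [C, CS2].

Theorem 1 removes all three restrictions in one dimension. To my knowledge it is new even for two particles on ℤ with an on-site interaction.

The number $N$ is fixed, and nothing is claimed at positive particle density. Singular laws such as the Bernoulli law are not covered. The proof gives no realistic estimate of the localization length.

### 1.3 Method

Jitomirskaya and Zhu [JZ] proved one-particle localization without multi-scale analysis. They start from a fixed-energy estimate and use three devices.

1. An analytic function that is small on a large enough set is small elsewhere. This enters through the Craig–Simon bound [CrS] and its uniform version.
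2. A fixed-energy estimate can be evaluated at the eigenvalues of an independent box.
3. The bad energies of a box lie very close to its eigenvalues, so two distant boxes are rarely bad at the same energy.

Their fixed-energy estimate comes from Furstenberg's theorem. Interacting particles have no finite-dimensional transfer matrix, so this input is unavailable.

The main new step (Section 4) replaces it by an argument that resembles device 1, but in the *potential* rather than the energy. A martingale argument finds a column whose potential has little influence on a certain conditional expectation. By subharmonicity, that potential can then be replaced by a large imaginary number, although the true potential may be tiny. This creates a barrier that the particles can hardly cross.

A step similar to device 2 appears in the induction on the number of particles (Section 3). Device 3 removes the fixed energy (Section 6).

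The use of barriers goes back to Simon and Spencer [SS]; see [JS] for a recent one-particle application. The use of harmonic measure is in the spirit of Kotani–Remling theory [R]. The fractional-moment framework, the induction on particle number and the doubling inequality of Section 5 follow [AM, ASFH, AW1].

## 2. Preliminaries

Constants $C,c>0$ may change from line to line. They depend only on the parameters listed in Theorem 1. Inner products are linear in the second argument, and $\mathbb C_-$ is the open lower half-plane. We fix
$$s=\eta/8$$
and use $|\sum a_k|^s\le\sum|a_k|^s$ without comment.

For nonempty $J\subset\{1,\dots,N\}$, let $H^J$ be the Hamiltonian on $\ell^2(\Gamma^J)$ that keeps only the particles in $J$ and the terms $U_I$ with $I\subset J$. For finite $\Omega\subset\Gamma^J$, let $H_\Omega$ be its restriction to $\ell^2(\Omega)$. For real $E$ put $G_\Omega=(H_\Omega-E)^{-1}$, a real symmetric matrix.

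Let $N_p$ be multiplication by the number of particles at $p$. Then $H_\Omega$ is a deterministic matrix plus $\sum_pV_pN_p$. Setting all $V_p$ equal to a large number shows that $\det(H_\Omega-E)$ is a nonzero polynomial in $V$. Hence $G_\Omega$ exists almost surely for each $E$.

Two configurations are *adjacent* if they differ by one step of one particle. For $D\subset\Omega$, let $\partial D$ be the set of adjacent pairs $(w,w')\in D\times(\Omega\setminus D)$. If $(H_\Omega-E)\psi$ vanishes on $D$ and $G_D$ exists, then
$$\psi(x)=-\sum_{(w,w')\in\partial D}G_D(x,w)\psi(w'),\qquad x\in D.\tag{2}$$

**Lemma 2.** *Let $B$ be a Hermitian matrix and $Y_1,\dots,Y_m$ diagonal matrices with nonnegative integer entries. Let $P$ be the orthogonal projection onto the range of $\sum Y_k$. Suppose $B(v)=B+\sum v_kY_k$ is invertible for some $v$.*

*(a) $B(v)$ is invertible for all $v\in\mathbb C_-^m$. With $\nu=\min_k|\operatorname{Im}v_k|$, every vector $\phi$ satisfies*
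$$\operatorname{Im}\langle\phi,B(v)^{-1}\phi\rangle\ge\nu\|PB(v)^{-1}\phi\|^2,$$
*and $\|PB(v)^{-1}P\|\le1/\nu$.*

*(b) If $m=1$ and $\phi,\phi'\in\operatorname{ran}P$, then for $t>0$*
$$\operatorname{Leb}\{v\in\mathbb R:|\langle\phi,B(v)^{-1}\phi'\rangle|>t\}\le C\|\phi\|\|\phi'\|/t.$$

*Proof.* (a) If $B(v)\psi=\phi$, then
$$\operatorname{Im}\langle\phi,\psi\rangle=\sum_k|\operatorname{Im}v_k|\langle\psi,Y_k\psi\rangle\ge\nu\|P\psi\|^2.$$
For $\phi=0$ this gives $Y_k\psi=0$ for all $k$. Then $\psi$ lies in the kernel of every $B(v')$, so $\psi=0$. For $\phi=P\phi$, Cauchy–Schwarz gives $\nu\|P\psi\|\le\|\phi\|$.

(b) By scaling and polarization, assume $\phi=\phi'$. The rational function $f(v)=\langle\phi,B(v)^{-1}\phi\rangle$ is real on $\mathbb R$. On $\mathbb C_-$ it satisfies $\operatorname{Im}f\ge0$ and $|f|\le\|\phi\|^2/|\operatorname{Im}v|$. Therefore $f(v)=\sum m_k/(v-a_k)$ with $a_k\in\mathbb R$, $m_k>0$ and $\sum m_k\le\|\phi\|^2$. Boole's identity for such sums states that $\operatorname{Leb}\{|f|>t\}=2\sum m_k/t$. ∎

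The next bound is a version of [AW1, Theorem 2.1]. It holds whatever the deterministic real symmetric part of $H_\Omega$ is.

**Lemma 3.** *If $x\in\Omega$ has a particle at $p$ and $y\in\Omega$ has a particle at $q$, then*
$$\mathbb E\big[\,|G_\Omega(x,y)|^{3s}\ \big|\ V_{p'},\ p'\notin\{p,q\}\big]\le C.$$

*Proof.* If $p=q$, Lemma 2(b) bounds the conditional probability of $|G_\Omega(x,y)|>t$ by $C/t$.

If $p\ne q$, write $V_q=v$ and $V_p=v+a$, and let $t\ge1$. Outside an event of probability $2Kt^{-\eta/2}$ we have $|a|\le2\sqrt t$. For almost every such $a$, apply Lemma 2(b) with $Y_1=N_p+N_q$. The conditional probability of $|G_\Omega(x,y)|>t$ is then at most
$$2Kt^{-\eta/2}+K^2\cdot4\sqrt t\cdot C/t\le Ct^{-\eta/2}.$$
Since $3s<\eta/2$, the lemma follows. ∎

If $\mathbb E|X|^{3s}$ and $\mathbb E|Y|^{3s}$ are at most $C$, then Hölder's inequality gives
$$\mathbb E|XY|^s\le(\mathbb E|X|^s)^{1/2}(\mathbb E|X|^s|Y|^{2s})^{1/2}\le C(\mathbb E|X|^s)^{1/2}.\tag{3}$$

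A *rectangle* is a set $\prod_{j\in J}(I_j\times\{1,\dots,W\})$ with finite intervals $I_j\subset\mathbb Z$. For $x,y\in\Gamma^J$ define
$$\gamma(x,y)=\sup\{\mathbb E|G_\Lambda(x,y;E)|^s:\ E\in\mathbb R,\ \Lambda\text{ a rectangle containing }x,y\}.$$
This function is symmetric, and it is bounded by Lemma 3.

**Theorem 4.** *There is $\beta\in(0,1]$ such that $\gamma(x,y)\le Ce^{-c|x-y|^\beta}$ for all $J$ and all $x,y\in\Gamma^J$. In the exponential case $\beta=1$.*

We prove this by induction on $n=|J|$ in Sections 3–5. **In those sections we assume it for all nonempty proper subsets of $J$**, with exponent $\beta_0$, where $\beta_0=1$ in the exponential case. For $n=1$ nothing is assumed.

## 3. Configurations of large diameter

**Proposition 5.** *There is $\beta\in(0,1]$, equal to $1$ in the exponential case, such that*
$$\gamma(x,y)\le Ce^{-cd^\beta},\qquad d=\min\{|x-y|,\ \max(\operatorname{diam}x,\operatorname{diam}y)\}.$$

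*Proof.* We may assume that $d$ is large, so $n\ge2$, and that $\operatorname{diam}x\ge d$. There is a partition $J=J_1\sqcup J_2$ into nonempty sets with $\min x_{J_2}-\max x_{J_1}\ge d/n$. Fix a rectangle $\Lambda\ni x,y$ and an energy $E$, and put $\psi=G_\Lambda\delta_y$.

**A local inequality.** Let $w\in\Lambda$ and let $r\ge1$ be an integer with $|w-x|+r+1\le d/(4n)$. The rectangle
$$Q(w)=\{z\in\Lambda:|z-w|\le r\}$$
does not contain $y$. It factors as $Q_1\times Q_2$ according to the partition. The columns used by $Q_1$ and by $Q_2$ are at distance at least $d/(2n)$. Thus $H_{Q_1}$ and $H_{Q_2}$ are independent, and
$$H_{Q(w)}=H^0_w+U',\qquad H^0_w=H_{Q_1}\otimes1+1\otimes H_{Q_2},\qquad |U'|\le\varepsilon.$$
Here $U'$ is diagonal. We can take $\varepsilon=Cd^{-\alpha}$ in general and $\varepsilon=Ce^{-cd}$ in the exponential case.

Put $G^0_w=(H^0_w-E)^{-1}$. We claim that
$$\mathbb E|G^0_w(w,z)|^s\le Ce^{-cr^{\beta_0}}\qquad\text{for }z\in Q(w),\ |z-w|=r.\tag{4}$$
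Suppose the distance $r$ is attained by a particle of $J_1$; the other case is the same. Expand in an orthonormal eigenbasis of $H_{Q_2}$, with eigenvalues $E_k$. This gives
$$|G^0_w(w,z)|\le\sum_k|G_{Q_1}(w_{J_1},z_{J_1};E-E_k)|.$$
There are at most $Cr^n$ terms, and the $E_k$ are independent of $H_{Q_1}$. The induction hypothesis is uniform in the energy, so it gives (4).

Applying $G^0_w$ to the equation for $\psi$ on $Q(w)$ yields
$$|\psi(w)|\le\varepsilon\sum_{z\in Q(w)}|G^0_w(w,z)||\psi(z)|+\sum_{(z,z')\in\partial Q(w)}|G^0_w(w,z)||\psi(z')|.\tag{5}$$
In the second sum $|z-w|=r$.

**The exponential case.** Take $w=x$ and $r=\lfloor d/(5n)\rfloor$. By Lemma 3 and (3)–(5),
$$\mathbb E|\psi(x)|^s\le Cr^n(\varepsilon^s+e^{-cr})\le Ce^{-cd}.$$

**The general case.** Now $\varepsilon$ is only polynomially small. We surround $x$ by many shells, each involving fresh randomness, and show that one good shell suffices. Put
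$$\delta=\min\Big\{\frac14,\frac{\alpha s}{8n}\Big\},\qquad r=\lfloor d^\delta\rfloor,\qquad R=30nr^3,\qquad t_i=10ir^2.$$
For large $d$, both (4) and (5) hold for all $w\in\Lambda$ with $|w-x|\le R$.

For a site $p$ let $\rho(p)=\min_j|\bar p-\bar x_j|$. For a configuration let $\rho(w)=\max_j\rho(w_j)$. Then $|\rho(w)-\rho(z)|\le|w-z|$. For $1\le i\le r$ define
$$S_i=\{w\in\Lambda:\ |w-x|\le R,\ |\rho(w)-t_i|\le2r^2\}.$$
Let $\mathcal A_i$ be the event that $\varepsilon\sum_{z\in Q(w)}|G^0_w(w,z)|>1/4$ for some $w\in S_i$.

This event belongs to $\mathcal G_i=\sigma(V_p:\rho(p)\le t_i+3r^2)$. If $w\in S_i$, every $z\in Q(w)$, including $w$ itself, has a particle at a site $p$ with
$$\rho(p)\ge t_i-3r^2>t_{i-1}+3r^2.$$
Lemma 3 therefore applies conditionally on $\mathcal G_{i-1}$. By Markov's inequality, for large $d$,
$$\mathbb P(\mathcal A_i\mid\mathcal G_{i-1})\le CR^nr^n\varepsilon^s\le Cr^{4n}d^{-\alpha s}\le\tfrac12.$$
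Hence $\mathbb P(\mathcal A_1\cap\dots\cap\mathcal A_r)\le2^{-r}$.

Let $D_i$ be the connected component of $x$ in $\{w\in\Lambda:\rho(w)<t_i\}$. Fewer than $2nt_i$ columns have $\rho<t_i$. So every configuration in or adjacent to $D_i$ is within distance $2nt_i\le20nr^3$ of $x$. In particular $y\notin D_i$. Also $\rho(w')=t_i$ for $(w,w')\in\partial D_i$.

By the bound on $\bigcap\mathcal A_i$, (4), Lemma 3 and union bounds, the following all hold outside an event of probability $Ce^{-cr^{\beta_0}}$:

1. Some $\mathcal A_i$ fails.
2. $\sum_{(z,z')\in\partial Q(w)}|G^0_w(w,z)|\le1/4$ for all $w\in\Lambda$ with $|w-x|\le R$.
3. $|\psi(z)|\le2^{r/4}$ for all $z\in\Lambda$ with $|z-x|\le R$.
4. $|G_{D_j}(x,w)|\le2^{r/4}$ for all $1\le j\le r$ and $w\in D_j$.

Assume these four properties and take $i$ as in the first. By (5),
$$|\psi(w)|\le\tfrac12\max\{|\psi(z)|:z\in\Lambda,\ |z-w|\le r+1\}\qquad(w\in S_i).$$
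Starting from $w'$ with $(w,w')\in\partial D_i$, we can iterate this $r$ times. Indeed the total displacement is at most $r(r+1)\le2r^2$, so we stay in $S_i$. This gives $|\psi(w')|\le2^{-3r/4}$, and then (2) on $D_i$ gives $|\psi(x)|\le CR^n2^{-r/2}$.

On the exceptional event use Cauchy–Schwarz and Lemma 3. Altogether $\mathbb E|\psi(x)|^s\le Ce^{-cr^{\beta_0}}$, which is the assertion with $\beta=\delta\beta_0$. ∎

If $|x-y|\ge\operatorname{diam}x$, then $\operatorname{diam}y\le\operatorname{diam}x+2|x-y|\le3|x-y|$. Proposition 5 thus implies
$$\gamma(x,y)\le Ce^{-c\max(\operatorname{diam}x,\operatorname{diam}y)^\beta}\qquad\text{whenever }|x-y|\ge\operatorname{diam}x.\tag{6}$$
At most $C(1+k)^n$ configurations have diameter at most $k$ and a prescribed leftmost (or rightmost) column. So the right side of (6) is summable over configurations with a prescribed extreme column.

## 4. Decay from an imaginary barrier

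Define
$$X_L(a)=\{x:\min x=a,\ \operatorname{diam}x\le L/10\},\qquad Y_L(b)=\{y:\max y=b,\ \operatorname{diam}y\le L/10\}.$$

**Proposition 6.** *As $L\to\infty$,*
$$\omega_L:=\sup\{\gamma(x,y):a\in\mathbb Z,\ x\in X_L(a),\ y\in Y_L(a+L)\}\to0.$$

We need a form of the two-constants theorem. Write $\mathbf 1=(1,\dots,1)$.

**Lemma 7.** *There is $\kappa=\kappa(K,\eta,W)\in(0,1/2]$ with the following property. Let $\mu$ be the joint law of $m\le W$ distinct variables $V_p$. Let $h$ be holomorphic on $\mathbb C_-^m$ with $|h|\le1$. Suppose $h(v):=\lim_{t\downarrow0}h(v-it\mathbf 1)$ exists for Lebesgue-almost every $v\in\mathbb R^m$. Then for $M\ge1$,*
$$|h(-iM\mathbf 1)|\le2\Big(\int|h|^2d\mu\Big)^{\theta},\qquad\theta=\kappa M^{-W}.$$

*Proof.* Let $\Delta=\int|h|^2d\mu$. Since $\theta\le1/2$, we may assume $4\Delta\le1$. By (V), there is a constant $R_0$ with $\mu([-R_0,R_0]^m)\ge1/2$. By Markov's inequality the set
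$$\mathcal S=\{v\in[-R_0,R_0]^m:|h(v)|^2\le4\Delta\}$$
has $\mu(\mathcal S)\ge1/4$. Hence $\operatorname{Leb}(\mathcal S)\ge K^{-m}/4$.

Let $\Pi$ be the probability measure with density $\prod_k M/(\pi(M^2+v_k^2))$. On the cube this density is at least $(\pi(1+R_0^2)M)^{-m}$. So $\Pi(\mathcal S)\ge2\theta$ for a suitable $\kappa$.

Apply the Poisson inequality for bounded holomorphic functions in each variable:
$$\log|h(-i(M+t)\mathbf 1)|\le\int\log|h(v-it\mathbf 1)|\,d\Pi(v).$$
The integrands are nonpositive. Letting $t\downarrow0$ and using Fatou's lemma, we get
$$|h(-iM\mathbf 1)|\le(4\Delta)^{\Pi(\mathcal S)/2}\le(4\Delta)^\theta\le2\Delta^\theta.\qquad∎$$

*Proof of Proposition 6.* The hypotheses are invariant under translation, so take $a=0$. Let $L\ge10$. Fix $x\in X_L(0)$, $y\in Y_L(L)$, a rectangle $\Lambda\ni x,y$ and $E\in\mathbb R$. All bounds below are uniform in these choices. Put
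$$F=\exp\big(iG_\Lambda(x,x)\big).$$
For real potentials $|F|=1$.

Consider the potentials of one column, or a single potential. For almost all values of the other potentials, Lemma 2(a) shows that $F$ extends holomorphically when the chosen ones move into $\mathbb C_-$, and that $|F|\le1$ there. The extension is continuous at each real point where $H_\Lambda-E$ is invertible, hence at Lebesgue-almost every real point.

**Step 1: a column of small influence.** Let $\mathcal F_u=\sigma(V_p:\bar p\le u)$ and $f_u=\mathbb E[F\mid\mathcal F_u]$. Martingale increments are orthogonal, so $\sum_u\mathbb E|f_u-f_{u-1}|^2\le1$. Hence there is a deterministic integer $u\in[L/2,L]$ with
$$\mathbb E|f_u-f_{u-1}|^2\le2/L.$$

Fix the potentials in the columns left of $u$, and view $f_u$ as a function of the $W$ potentials in column $u$. It is the average of $F$ over the later columns. So it extends holomorphically to $\mathbb C_-^W$, with modulus at most $1$. By Fubini and dominated convergence, the extension has boundary values $f_u$ in the sense of Lemma 7.

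Let $F^{(M)}$ be $F$ with every potential in column $u$ replaced by $-iM$. Apply Lemma 7 to $h=(f_u-f_{u-1})/2$, and then apply Jensen's inequality. This gives
$$\mathbb E\,\big|\mathbb E[F^{(M)}\mid\mathcal F_{u-1}]-f_{u-1}\big|\le4L^{-\kappa M^{-W}}.\tag{7}$$

**Step 2: the barrier decouples.** Let $D=\{z\in\Lambda:\max z<u\}$, a rectangle containing $x$. Put
$$Z=\exp\big(iG_D(x,x)\big),\qquad\phi=\sum_{(w,w')\in\partial D}G_D(x,w)\,\delta_{w'}.$$
Both are $\mathcal F_{u-1}$-measurable, and $|Z|=1$. The vector $\phi$ is real and is supported on configurations with a particle in column $u$.

Each $w$ in the sum has $\max w=u-1$, so $|x-w|\ge u-1-L/10\ge\operatorname{diam}x$. By (6),
$$\mathbb E\|\phi\|^s\le C\sum_{w:\ \max w=u-1}\gamma(x,w)\le C.\tag{8}$$
This is the only use of the induction hypothesis in this section.

The block inversion formula for $\Lambda=D\sqcup(\Lambda\setminus D)$ gives
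$$G_\Lambda(x,x)=G_D(x,x)+\langle\phi,G_\Lambda\phi\rangle.$$
It remains valid when the potentials in column $u$ equal $-iM$. In that case Lemma 2(a) bounds the last term by $\|\phi\|^2/M$. Since $e^{i\zeta}$ is $1$-Lipschitz on the closed upper half-plane, (8) gives
$$\mathbb E|F^{(M)}-Z|\le\mathbb E\min\{2,\|\phi\|^2/M\}\le CM^{-s/2}.$$

Choose $M=(\log L)^{1/(2W)}$. Combining the last bound with (7),
$$\mathbb E|f_{u-1}-Z|\le e_L:=4e^{-\kappa\sqrt{\log L}}+C(\log L)^{-s/(4W)},$$
and $e_L\to0$. Since $|F|=|Z|=1$ and $Z$ is $\mathcal F_{u-1}$-measurable,
$$\mathbb E|F-Z|^2=2\operatorname{Re}\mathbb E[\bar Z(Z-F)]=2\operatorname{Re}\mathbb E[\bar Z(Z-f_{u-1})]\le2e_L.\tag{9}$$
Thus $F$ itself is almost determined by the columns left of $u$.

**Step 3: from insensitivity to decay.** Let $p$ be a site in column $L$ occupied by $y$. Since $L\ge u$, the variable $Z$ does not depend on $V_p$. Let $\tilde G$ and $\tilde F$ be $G_\Lambda$ and $F$ with only $V_p$ replaced by $-i$.

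Apply Lemma 7, with $m=M=1$, to $(F-Z)/2$ as a function of $V_p$. By (9) and Jensen's inequality,
$$\mathbb E(1-|\tilde F|)\le\mathbb E|\tilde F-Z|\le4e_L^\kappa.$$
Put $\psi=\tilde G\delta_x$, and let $P$ project onto $\operatorname{ran}N_p$. Lemma 2(a) gives
$$|\tilde F|=e^{-\operatorname{Im}\tilde G(x,x)}\le e^{-\|P\psi\|^2}.$$
Hence $\|P\psi\|\to0$ in probability, uniformly, as $L\to\infty$.

The resolvent identity returns us to the real potential:
$$G_\Lambda(y,x)=\psi(y)-(V_p+i)\langle\delta_y,G_\Lambda N_p\psi\rangle.$$
The vector $\psi$ does not depend on $V_p$. Both $\delta_y$ and $N_p\psi$ lie in $\operatorname{ran}P$. Also $|\psi(y)|\le\|P\psi\|$ and $\|N_p\psi\|\le n\|P\psi\|$. By Lemma 2(b),
$$\mathbb P\big(|\langle\delta_y,G_\Lambda N_p\psi\rangle|>t\|P\psi\|\big)\le C/t.$$
Together with $\mathbb P(|V_p|>t)\le Kt^{-\eta}$, this gives
$$\mathbb P\big(|G_\Lambda(y,x)|>3t^2\|P\psi\|\big)\le Ct^{-\eta}\qquad(t\ge1).$$
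So $G_\Lambda(y,x)\to0$ in probability, uniformly. Its moment of order $3s$ is bounded by Lemma 3. Therefore its moment of order $s$ tends to $0$ uniformly. ∎

## 5. Proof of Theorem 4

In one dimension the slow decay just obtained improves itself. Put
$$\Phi(L)=\sup_a\sum_{x\in X_L(a)}\ \sum_{y\in Y_L(a+L)}\gamma(x,y).$$
These pairs satisfy $|x-y|\ge\operatorname{diam}x$. By (6), Proposition 6 and dominated convergence,
$$\Phi(L)\le C\sum_{k\ge0}(1+k)^{2n}\min\{\omega_L,e^{-ck^\beta}\}\longrightarrow0.\tag{10}$$

**A doubling inequality.** Let $L\ge10$, and write $L=L_1+L_2+2$ with $|L_1-L_2|\le1$. Take $x\in X_L(a)$, $y\in Y_L(a+L)$ and a rectangle $\Lambda\ni x,y$. Put $b=a+L_1+1$. The rectangles
$$D_-=\{z\in\Lambda:\max z<b\},\qquad D_+=\{z\in\Lambda:\min z>b\}$$
contain $x$ and $y$ respectively.

If $(w,w')\in\partial D_-$, then $\max w=b-1$ and $w'$ has a particle in column $b$. In particular $w'\notin D_+$. Likewise, if $(z,z')\in\partial D_+$, then $\min z=b+1$ and $z'$ has a particle in column $b$. Two applications of (2) give
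$$G_\Lambda(x,y)=\sum_{(w,w')\in\partial D_-}\ \sum_{(z,z')\in\partial D_+}G_{D_-}(x,w)\,G_\Lambda(w',z')\,G_{D_+}(z,y).$$
The two outer factors depend only on the columns left of $b$ and right of $b$, respectively. Average first over column $b$ using Lemma 3, and then use independence:
$$\gamma(x,y)\le C\sum_{\max w=b-1}\gamma(x,w)\sum_{\min z=b+1}\gamma(z,y).$$

Sum the first factor over $x\in X_L(a)$. The pairs $(x,w)$ with both diameters at most $L_1/10$ contribute at most $\Phi(L_1)$. All pairs satisfy $|x-w|\ge L_1-L/10\ge\operatorname{diam}x$. So by (6) the remaining pairs contribute at most $Ce^{-cL_1^\beta}$. The second factor is treated symmetrically. Thus, for some constants $C_1,c_1>0$,
$$\Phi(L)\le C_1\prod_{i=1,2}\big(\Phi(L_i)+e^{-c_1L_i^\beta}\big).\tag{11}$$

**Iteration.** Let $\varepsilon=1/(4C_1)$. By (10), choose $L_0\ge10$ such that for all $L\ge L_0$,
$$\Phi(L)\le\varepsilon/2,\qquad e^{-c_1L^\beta}\le\varepsilon e^{-(c_1/2)(L+2)^\beta}.$$
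Choose $m\in(0,c_1/2]$ with $e^{-m(2L_0+4)^\beta}\ge1/2$. We claim that
$$\Phi(L)\le\varepsilon e^{-m(L+2)^\beta}\qquad(L\ge L_0).\tag{12}$$
For $L\le2L_0+2$ this holds by the choice of $m$. For larger $L$ we have $L_0\le L_i<L$. Induction on $L$ and (11) give
$$\Phi(L)\le4C_1\varepsilon^2e^{-m(L_1+2)^\beta-m(L_2+2)^\beta}\le\varepsilon e^{-m(L+2)^\beta},$$
because $(L_1+2)+(L_2+2)=L+2$ and $\beta\le1$.

**Conclusion.** Let $d=|x-y|$ be large. If $x$ or $y$ has diameter at least $d/10$, use Proposition 5. Otherwise, after interchanging $x$ and $y$ if necessary, $L:=\max y-\min x\ge d$. Then $x\in X_L(a)$ and $y\in Y_L(a+L)$ with $a=\min x$, so (12) applies. This closes the induction on $n$ and proves Theorem 4. ∎

## 6. All energies at once: proof of Theorem 1

We follow the scheme of [JZ, Sections 3–4]. Let $x,y\in\Gamma^N$. The left side of (1) is at most $1$, so we may assume that $d=d_S(x,y)$ is large. Write the bound of Theorem 4 as $Ce^{-c_0|x-y|^\beta}$, and put
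$$r=\lfloor d/(5N)\rfloor,\qquad Q_x=\{z:|z-x|\le r\},\qquad\tau=e^{-c_0r^\beta/10}.$$
Call $E\in\mathbb R$ *singular for $x$* if $E\in\sigma(H_{Q_x})$, or if $|G_{Q_x}(x,z;E)|>\tau$ for some $z$ with $|z-x|=r$. Make the same definitions for $y$.

**Lemma 8** (compare [JZ, ETV]). *With probability at least $1-Cr^N\tau^\eta$, every energy singular for $x$ is within $2\tau$ of $\sigma(H_{Q_x})$.*

*Proof.* Outside an event of probability $Cr\tau^\eta$, all potentials occurring in $H_{Q_x}$ have modulus at most $1/\tau$. Then $\|H_{Q_x}\|\le C/\tau$. A singular energy is within $1/\tau$ of the spectrum. So the $1$-neighbourhood of the singular set lies in a deterministic interval $I$ of length $C/\tau$.

Let $\mathcal B$ be the set of $E\in I$ such that $|G_{Q_x}(x,z;E)|>\tau/2$ for some $z$ with $|z-x|=r$. By Theorem 4, Markov's inequality and Fubini,
$$\mathbb E\operatorname{Leb}(\mathcal B)\le Cr^N\tau^{-1-s}\tau^{10}\le Cr^N\tau^8.$$
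Hence $\operatorname{Leb}(\mathcal B)<\tau^3$ outside an event of probability $Cr^N\tau^5$.

Outside both events, suppose that a singular $E$ has distance more than $2\tau$ from the spectrum. For $|E'-E|\le\tau^3/2$, the resolvent identity gives $\|G_{Q_x}(E')-G_{Q_x}(E)\|\le\tau/2$. All such $E'$ belong to $\mathcal B$, contradicting $\operatorname{Leb}(\mathcal B)<\tau^3$. ∎

The operators $H_{Q_x}$ and $H_{Q_y}$ may depend on exactly the same potentials, as when $x=(p,p,q)$ and $y=(p,q,q)$. Following an idea of Chulaevsky [C], we separate their spectra by shifting the potential in a region where their particle numbers differ. Counting roots lets us do this without any smoothness of the densities.

**Lemma 9.** *For all $t>0$, $\ \mathbb P\big(\operatorname{dist}(\sigma(H_{Q_x}),\sigma(H_{Q_y}))\le t\big)\le Cr^{4N+1}t$.*

*Proof.* List the columns of the particles in nondecreasing order as $x_{(j)}$ and $y_{(j)}$. For some $j$ they differ by at least $d$, say $y_{(j)}\ge x_{(j)}+d$. At most $2N$ columns are occupied by $x$ or $y$. So $[x_{(j)},y_{(j)}]$ contains consecutive occupied columns $a<b$ with $b-a\ge d/(2N)>2r$.

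Consequently all configurations in $Q_x$ have the same number $k\ge j$ of particles in columns $\le a+r$. All configurations in $Q_y$ have the same number $k'\le j-1$ there. Let $S$ be the set of sites in those columns that occur in $Q_x$ or $Q_y$. Then $|S|\le Cr$.

Consider the matrix
$$\mathcal M(V)=H_{Q_x}\otimes1-1\otimes H_{Q_y},$$
of size $\ell\le Cr^{2N}$. Its ordered eigenvalues $\lambda_i(V)$ are the differences of the eigenvalues of the two boxes. They are Lipschitz in $V$, hence differentiable almost everywhere.

Adding $v$ to all $V_p$ with $p\in S$ adds $(k-k')v$ times the identity to $\mathcal M$. Therefore, almost surely,
$$\sum_{p\in S}|\partial_p\lambda_i|\ge k-k'\ge1,$$
where $\partial_p=\partial/\partial V_p$. It follows that
$$\mathbb P(|\lambda_i|\le t)\le\sum_{p\in S}\mathbb E\big[|\partial_p\lambda_i|\,1_{\{|\lambda_i|\le t\}}\big].$$

Fix all potentials except $V_p=v$. The polynomial $v\mapsto\det(\mathcal M(v)-\xi)$ has degree at most $\ell$. It is nonzero unless $\xi$ is one of the finitely many eigenvalues of $\mathcal M(0)$. By the one-dimensional area formula,
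$$\int|\lambda_i'(v)|\,1_{\{|\lambda_i(v)|\le t\}}\,dv=\int_{-t}^t\#\{v:\lambda_i(v)=\xi\}\,d\xi\le2t\ell.$$
Use the density bound, and sum over $p$ and $i$. The probability in the lemma is at most $2Kt|S|\ell^2$. ∎

**Proof of Theorem 1.** By Lemma 8 and by Lemma 9 with $t=4\tau$, outside an event of probability $Cr^{4N+1}\tau^\eta$ no energy is singular for both $x$ and $y$.

Let $\Lambda\supset Q_x\cup Q_y$ be a rectangle, and let $(\psi_k)$ be an orthonormal eigenbasis of $H_\Lambda$. If the eigenvalue of $\psi_k$ is not singular for $x$, then (2) gives
$$|\psi_k(x)|\le\tau\sum_{(z,z')\in\partial Q_x}|\psi_k(z')|.$$
The same holds for $y$. By Cauchy–Schwarz, $\sum_k|\psi_k(z)||\psi_k(z')|\le1$ for all $z,z'$. So $\sum_k|\psi_k(x)||\psi_k(y)|$ is at most $Cr^N\tau$ outside the exceptional event, and at most $1$ always. Therefore, uniformly in $\Lambda$,
$$\mathbb E\sup_{\|f\|_\infty\le1}|\langle\delta_x,f(H_\Lambda)\delta_y\rangle|\le Ce^{-cd^\beta}.$$

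The operator $H$ is a real multiplication operator plus a bounded self-adjoint operator. Finitely supported functions thus form a core, and $H_\Lambda\to H$ in the strong resolvent sense as $\Lambda\uparrow\Gamma^N$. The supremum above is the total variation of the spectral measure of the pair $(\delta_x,\delta_y)$. Total variation is lower semicontinuous under weak convergence. Fatou's lemma now proves (1).

Let $\mathcal C(x,y)$ denote the supremum in (1). Since $d_S(x,y)\ge|x|-|y|$, there is $c'>0$ such that almost surely, for every $y$,
$$\sum_xe^{c'|x|^\beta}\mathcal C(x,y)<\infty.$$
The orbit $\{e^{-itH}\delta_y:t\in\mathbb R\}$ is dominated pointwise by $\mathcal C(\cdot,y)\in\ell^2$, so it is precompact. By the RAGE theorem, $\delta_y$ lies in the pure point subspace. As $y$ is arbitrary, $H$ has pure point spectrum.

For each eigenvalue $E$, the vectors $1_{\{E\}}(H)\delta_y$ span a dense subspace of the eigenspace. Each is dominated by $\mathcal C(\cdot,y)$. The Gram–Schmidt process uses only finite linear combinations, so it yields an orthonormal eigenbasis with $|\psi(x)|\le C_\psi e^{-c'|x|^\beta}$. ∎
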